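# Path axioms in modal logic: the finite model property and the boundary of decidability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every logic $\mathbf K\oplus\Box^m p\to\Box^n p$ has the finite model property and is decidable, and that the same holds for the logics of $n$-transitive frames. This settles the remaining half of a problem going back to Segerberg. We then classify all logics given by finitely many axioms $\Box^m p\to\Box^n p$: decidability and the finite model property coincide, and are characterized by a simple arithmetic condition. Two axioms can already give an undecidable logic. Finally, $\mathbf K\oplus\Box\Box p\to\Box\Box\Box p$ and its relatives, although decidable, have no primitive recursive decision procedure.

## 1. Introduction

Which first-order frame conditions give decidable modal logics? Universal Horn conditions always do [MOK]. For arbitrary universal conditions, Michaliszyn [M] recently showed that the question is itself undecidable. It has remained open for the simplest conditions that need existential quantifiers, the path inclusions $R^a\subseteq R^b$. These correspond to the axioms
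$$\Diamond^a p\to\Diamond^b p,\qquad\text{equivalently}\qquad \Box^b p\to\Box^a p .$$

Whether these logics have the finite model property (FMP) is asked in Problem 11.2 of Chagrov and Zakharyaschev [CZ], who trace the question to Segerberg. Wolter and Zakharyaschev [WZ, Problem 6] call it "perhaps one of the most intriguing open problems in Modal Logic".

### Previous results

- Gabbay [G] proved the FMP when $a=1$ or $b=1$.
- Zakharyaschev [Z] proved the FMP for all extensions of $\mathbf{K4}$ by modal reduction principles, that is, axioms $\mathsf Mp\to\mathsf Np$ where $\mathsf M,\mathsf N$ are strings of modalities. He posed the corresponding question over $\mathbf K$.
- For axioms with $a<b$, Lyon and Ostropolski-Nalewaja [LO] proposed a decision procedure, and Knudstorp [Kn] proved the FMP.
- For $a>b\ge2$, Kudinov and Shapirovsky [KS] proved the FMP after adding an axiom of bounded height.

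The case $a>b\geq 2$ itself has remained open, starting with $\Diamond^3p\to\Diamond^2p$. So has the FMP, for $n\ge 2$, of the logics axiomatized by
$$\mathrm{Trans}_n:\ \Diamond^{n+1}p\to\bigvee_{j=1}^n\Diamond^jp,\qquad \mathrm{wTrans}_n:\ \Diamond^{n+1}p\to\bigvee_{j=0}^n\Diamond^jp ;$$
see [D]. The preprint [LM] announced the FMP for $\Diamond^3p\to\Diamond^2p$, but the later papers [D, Kn] list this case as open. Theorem C below shows that no construction of countermodels of elementary size can establish it.

### New results

**Theorem A.** For all $a,b\ge0$ and $n\ge1$, the logics $\mathbf K\oplus\Diamond^ap\to\Diamond^bp$, $\mathbf K\oplus\mathrm{Trans}_n$ and $\mathbf K\oplus\mathrm{wTrans}_n$ have the FMP and are decidable.

Let $\Sigma$ be a finite set of pairs $(a,b)$ of distinct natural numbers, and put
$$\mathbf K_\Sigma=\mathbf K\oplus\{\Diamond^ap\to\Diamond^bp:(a,b)\in\Sigma\}.$$
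Call $(a,b)$ an *expansion* if $a<b$ and a *contraction* if $a>b$.

- Let $m(\Sigma)$ be the least $b$ such that $\Sigma$ contains a contraction $(a,b)$. Put $m(\Sigma)=0$ if there is none.
- Let $N(\Sigma)$ be the submonoid of $(\mathbb N,+)$ generated by the numbers $b-a$, for expansions $(a,b)\in\Sigma$ with $a\le1$.
- Call $(a,b)\in\Sigma$ *critical* if $a<b<m(\Sigma)$ and $b-a\notin N(\Sigma)$.

**Theorem B.** The following are equivalent:

1. $\mathbf K_\Sigma$ has the FMP.
2. $\mathbf K_\Sigma$ is decidable.
3. $\Sigma$ has no critical pair.

In particular, taking $\Sigma=\{(2,3),(5,4)\}$, the logic
$$\mathbf K\oplus(\Box^3p\to\Box^2p)\oplus(\Box^4p\to\Box^5p)$$
is undecidable and lacks the FMP. So Zakharyaschev's theorem does not extend from $\mathbf{K4}$ to $\mathbf K$. Theorem B also shows that the metaproblem of [M] is decidable for path inclusions, with both answers occurring.

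**Theorem C.** Let $n>m\ge2$. Reachability in lossy channel systems reduces in polynomial time to every logic $L$ with
$$\mathbf K\oplus\Big(\Diamond^np\to\bigvee_{j\le m}\Diamond^jp\Big)\ \subseteq\ L\ \subseteq\ \mathbf K\oplus(\Diamond^{m+1}p\to\Diamond^mp).$$
Hence $L$ is hard for the hyper-Ackermannian class $\mathbf F_{\omega^\omega}$, and is not primitive recursive.

This applies to the logics of $\Diamond^np\to\Diamond^mp$, $\mathrm{Trans}_m$ and $\mathrm{wTrans}_m$. The sizes of their smallest countermodels therefore have no primitive recursive bound.

### Methods

The FMP proof selects maximal points, in the spirit of Fine [F]. Maximality is taken in a simulation order, and finiteness comes from Kruskal's theorem. That theorem was used, together with lossy channel lower bounds, for expanding products in [GKWZ], and recently for intuitionistic modal logics in [P, GKMS, FD]. The undecidability proof runs a computation on a hyperbolic grid, an idea going back to Robinson [R]. Both lower bounds use the chase from database theory, which was applied to these axioms in [LO].

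### Conventions

Walks may repeat vertices. A $k$-walk has $k$ edges, and $R^0$ is the identity. All axioms above are Sahlqvist formulas, so each logic they axiomatize is complete for the frames satisfying the corresponding inclusions. A finitely axiomatizable logic with the FMP is decidable. See [CZ] for both facts.

## 2. A finite selection lemma

We use three standard facts.

- Every first-order structure has an $\omega$-saturated elementary extension.
- **Kruskal's theorem** [Kr]. In every infinite sequence of finite rooted trees with labels from a finite set, some tree maps into a later one by an injection that preserves labels and the ancestor relation.
- In a well-quasi-order there is no infinite strictly decreasing sequence of downward closed sets. Every downward closed set is a finite union of *ideals*, that is, nonempty directed downward closed sets.

Consider a structure $(W,T,(R_e)_{e\in E},c)$, where $E$ is finite, $T$ and the $R_e$ are binary relations, and $c$ is a finite colouring given by unary predicates. The *pattern* of a walk $x_0R_{e_1}x_1\cdots R_{e_k}x_k$ is the word $c(x_0)e_1c(x_1)\cdots e_kc(x_k)$. Let $P(x,y)$ be the set of patterns of walks of **positive** length from $x$ to $y$.

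**Lemma 1.** Suppose that the structure is $\omega$-saturated, that $R_e\subseteq T$ for all $e$, and that $T^{d+1}\subseteq T$ for some $d\ge1$. Let $w\in W$. Then there are a finite set $X\subseteq W$ containing $w$ and relations $S_e$ on $X$ with the following properties. Write $S=\bigcup_eS_e$, and write $P_X$ for the pattern sets of $(X,(S_e),c)$. For all $x,y\in X$:

- **(a)** If $xR_ez$ with $z\in W$, then $xS_ez^*$ for some $z^*\in X$ of the same colour as $z$.
- **(b)** If $xS_ey$, there are $x',y'\in W$, coloured like $x,y$, with $x'R_ey'$ and $P(x',y')\subseteq P_X(x,y)$.
- **(c)** If $xS^ky$ with $k\ge0$, there is $y'\in W$, coloured like $y$, with $xT^ky'$ and $P(x,y')\subseteq P_X(x,y)$.

*Proof.* Note that $T^{id+1}\subseteq T$ for all $i\geq0$.

**Step 1: trees.** A *tree* is a finite rooted tree with coloured nodes. A point $x$ *realizes* a tree if some colour-preserving map sends the root to $x$ and every parent–child pair into $T$. This is a first-order property of $x$. Let $D(x)$ be the set of trees realized by $x$. Write $\rho\le\tau$ if every point realizing $\tau$ realizes $\rho$.

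The relation $\le$ is a well-quasi-order. To see this, label each node by its colour, its depth modulo $d$, and whether it is the root. An embedding of $\rho$ into $\tau$ as in Kruskal's theorem sends root to root. It sends each edge to a path of positive length congruent to $1$ modulo $d$. Hence $\rho\le\tau$.

Each $D(x)$ is an ideal, since two trees realized by $x$ can be glued at their roots.

**Step 2: simulation.** Write $x\preceq y$ if $D(x)\subseteq D(y)$. One-node trees show that this implies $c(x)=c(y)$. We claim:
$$\text{if }x\preceq x'\text{ and }xTy,\text{ then }x'Ty'\text{ for some }y'\succeq y.\tag{1}$$
For $\tau\in D(y)$, the point $x$ realizes the tree whose root has colour $c(x)$ and has $\tau$ as its only immediate subtree. Hence so does $x'$. Since $D(y)$ is directed, the conditions "$x'Ty'$" and "$y'$ realizes $\tau$", for $\tau\in D(y)$, are finitely satisfiable. Saturation gives $y'$.

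Define, for now on all of $W$,
$$xS_ey\iff\text{there are }x'\preceq x\text{ and }y'\succeq y\text{ with }x'R_ey'.$$
Induction on $k$, using (1), gives:
$$\text{if }xS^ky,\text{ then }xT^ky'\text{ for some }y'\succeq y.\tag{2}$$

**Step 3: finitely many successors dominate all others.** Fix $x$ and $e$. We find a finite $F_e(x)\subseteq S_e(x)$ such that every element of $S_e(x)$ lies $\preceq$-below an element of $F_e(x)$.

The set $U=\bigcup\{D(y):xS_ey\}$ is downward closed, so it is a union of ideals $I_1,\dots,I_r$. For each $j$, consider the following conditions on two variables $x',y'$:

- $x'R_ey'$;
- $x'$ does not realize $\rho$, for each $\rho\notin D(x)$;
- $y'$ realizes $\tau$, for each $\tau\in I_j$.

They are finitely satisfiable, because $I_j$ is directed and contained in $U$. Saturation gives $y_j\in S_e(x)$ with $I_j\subseteq D(y_j)$.

If $xS_ey$, then $D(y)$ is a directed subset of $I_1\cup\dots\cup I_r$. It is therefore contained in a single $I_j$, and $y\preceq y_j$. Put $F_e(x)=\{y_1,\dots,y_r\}$.

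**Step 4: termination.** Choose one representative point for each value of $D$, with $w$ among the representatives. Whether $xS_ey$ holds depends only on $D(x)$ and $D(y)$, so we may assume that each $F_e(x)$ consists of representatives. Let $X$ be the least set containing $w$ and closed under all $F_e$.

Suppose $X$ is infinite. König's lemma gives a walk $x_0Sx_1S\cdots$ of pairwise distinct representatives. Choose an infinite set of indices on which both $c(x_i)$ and $i\bmod d$ are constant.

For chosen indices $i<j$, (2) gives $x_iT^{j-i}y$ with $y\succeq x_j$. Since $d$ divides $j-i$, every $T$-successor of $y$ is a $T$-successor of $x_i$. Also $c(y)=c(x_i)$. Hence $x_j\preceq y\preceq x_i$.

The representatives are distinct, so $D(x_j)\subsetneq D(x_i)$. This gives an infinite strictly decreasing sequence of downward closed sets, a contradiction. So $X$ is finite. Restrict the $S_e$ to $X$.

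**Step 5: lifting walks.** We claim:
$$\text{if }x,y\in X,\ x'\preceq x\text{ and }y\preceq y',\text{ then }P(x',y')\subseteq P_X(x,y).\tag{3}$$
Take a walk $x'=u_0R_{e_1}u_1\cdots R_{e_k}u_k=y'$ with $k\ge1$, and put $z_0=x$. Suppose $1\le i<k$ and we have $z_{i-1}\in X$ with $z_{i-1}\succeq u_{i-1}$. Then $z_{i-1}S_{e_i}u_i$, so we can choose $z_i\in F_{e_i}(z_{i-1})$ with $z_i\succeq u_i$. At the last step,
$$z_{k-1}\succeq u_{k-1}\ R_{e_k}\ y'\succeq y,$$
so $z_{k-1}S_{e_k}y$. The walk $z_0,\dots,z_{k-1},y$ has the required pattern.

Now (a) follows from Step 3, (b) from (3) and the definition of $S_e$, and (c) from (2) and (3). ∎

## 3. The finite model property

Fix a model satisfying a formula $\varphi$ at a world $w$. The *type* of a world is the set of subformulas of $\varphi$ true there, with $\Box$ treated as an abbreviation. Suppose the vertices of some graph are labelled by types of worlds so that:

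- **(T1)** the labels at the ends of each edge are the types at the ends of some edge of the original model;
- **(T2)** if the label of a vertex contains $\Diamond\psi$, then the label of some successor contains $\psi$.

Read a valuation off the labels. By induction on formulas, each vertex satisfies exactly the subformulas in its label.

**Proposition 2.** Let $d\ge1$. Let $\mathcal C$ be the class of frames defined by a set of conditions
$$R^a\subseteq\bigcup_{j\in J}R^j,$$
where each $J$ is a finite set of positive integers. Suppose that, for each of these conditions with $a\ge2$, all frames in $\mathcal C$ satisfy $R^{a+di}\subseteq\bigcup_{j\in J}R^j$ for all $i\ge0$. Then every formula satisfiable in $\mathcal C$ is satisfiable in a finite member of $\mathcal C$.

*Proof.* Expand a model of $\varphi$ over $\mathcal C$ by the relation $T=\bigcup_{i\ge0}R^{1+di}$. Then $R\subseteq T$ and $T^{d+1}\subseteq T$. For each condition with $a\ge2$ we also have $T^a\subseteq\bigcup_{j\in J}R^j$. All these statements, and the conditions defining $\mathcal C$, are first-order. They persist in an $\omega$-saturated elementary extension.

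Colour the extension by types and apply Lemma 1 with the single relation $R$. Parts (b) and (a) give (T1) and (T2), so $\varphi$ is satisfiable in $(X,S)$.

Take a defining condition and suppose $xS^ay$. If $a=1$, take $x',y'$ from (b). Otherwise put $x'=x$ and take $y'$ from (c). In each case $x'R^jy'$ for some $j\in J$. Since $j>0$, the inclusion of pattern sets gives $xS^jy$. Hence $(X,S)\in\mathcal C$. ∎

With $d=1$, this proves the FMP of $\mathbf K\oplus\mathrm{Trans}_n$. The axiom $\mathrm{wTrans}_n$ also allows walks of length zero, which Lemma 1 does not lift. We handle it by applying the lemma to clusters.

**Proposition 3.** $\mathbf K\oplus\mathrm{wTrans}_n$ has the FMP.

*Proof.* Take an $\omega$-saturated model of $\varphi$ in which reachability coincides with $\bigcup_{j\le n}R^j$. A *cluster* is a class of mutual reachability. Define a structure on the set of clusters as follows.

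- $C\,T\,C'$ holds if $C\ne C'$ and $C'$ is reachable from $C$.
- For types $s,t$, the relation $C\,R_{s,t}\,C'$ holds if $C\neq C'$ and there is an edge from a world of type $s$ in $C$ to a world of type $t$ in $C'$.
- The colour of $C$ is the graph $G_C$ obtained from the subframe $C$ by identifying worlds of equal type. Its vertices are types.

There are finitely many colours, and $T$ is transitive. The structure is a definable quotient of the model, with definable relations, so it is $\omega$-saturated. Apply Lemma 1 with $d=1$ to the cluster of $w$.

Build a finite graph on the pairs $(C,s)$, where $C\in X$ and $s$ is a vertex of $G_C$. It has

- an *inner* edge $(C,s)\to(C,t)$ for each edge $(s,t)$ of $G_C$;
- an *outer* edge $(C,s)\to(C',t)$ whenever $C\,S_{s,t}\,C'$.

Label $(C,s)$ by $s$. By (b), the outer edges are well defined and (T1) holds. For (T2), take a world of type $s$ in $C$ and a witness for the diamond. If the witness lies in $C$, use an inner edge. Otherwise use (a).

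Now take any walk from $(C,s)$ to $(C',t)$. We need one of length at most $n$.

If all its edges are inner, then $C=C'$. Choose worlds of types $s$ and $t$ in $C$. They are joined by a walk of length at most $n$. That walk stays in $C$ and projects to inner edges.

Otherwise $CS^kC'$ for some $k\ge1$. By (c), there is $C''$ with $CTC''$, $G_{C''}=G_{C'}$ and $P(C,C'')\subseteq P_X(C,C')$. Take a walk of length at most $n$ from a world of type $s$ in $C$ to a world of type $t$ in $C''$. It changes cluster at least once, and these changes determine a pattern in $P(C,C'')$. Realize this pattern from $C$ to $C'$ in $X$. Corresponding clusters have the same colour, so the portions of the walk inside clusters can be copied as inner edges. The result is a walk of the same length from $(C,s)$ to $(C',t)$. ∎

**Proposition 4.** If $\Sigma$ has no critical pair, then $\mathbf K_\Sigma$ has the FMP.

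*Proof.* Put $m=m(\Sigma)$.

**Case 1: $m\ge1$.** Take a contraction $(n,m)\in\Sigma$ and put $d=n-m$. An expansion $(a,b)\in\Sigma$ with $a\ge2$ and $b<m$ has $b-a\in N(\Sigma)$. It therefore follows from the expansions with first coordinate at most $1$, and can be discarded.

Every remaining pair has $b\geq1$, and those with $a\ge2$ have $b\ge m$. Since $R^{k+d}\subseteq R^k$ for all $k\ge m$, the latter satisfy $R^{a+di}\subseteq R^{b+di}\subseteq R^b$. Proposition 2 applies.

**Case 2: $\Sigma$ contains a contraction $(n,0)$.** Take a rooted model. Suppose the root starts an $n$-walk $x_0\cdots x_n$. Then $x_n=x_0$. If $i<n$ and $x_iRy$, then $x_{i+1}R^ny$, so $y=x_{i+1}$. Thus the model is finite.

Otherwise the model has no $n$-walk. Its quotient by bisimilarity, in the variables of $\varphi$, is then finite. The quotient frame is a p-morphic image, so it validates $\mathbf K_\Sigma$.

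**Case 3: $\Sigma$ has no contraction.** This is Knudstorp's case [Kn]. We give a version of his construction, allowing $a\le1$ as well.

Take a model of $\varphi$ on a $\mathbf K_\Sigma$-frame, and let $r$ be the modal depth of $\varphi$. Write $x\sim_iy$ if $x,y$ agree on all formulas of depth at most $i$ in the variables of $\varphi$. The new worlds are the classes $[x]_i$, tagged with their *level* $i\in\{0,\dots,r\}$. Worlds of level $0$ see all worlds. For $i\ge1$, the world $[x]_i$ sees $[y]_j$ if and only if
$$j\ge i-1\quad\text{and}\quad xRy'\sim_{i-1}y\text{ for some }y'.$$
This is a well-defined finite model. By induction on formulas, $[x]_i$ agrees with $x$ on formulas of depth at most $i$. We also have:

- (α) If $k\le i$ and there is a $k$-walk from $[x]_i$ to $[z]_j$, then $j\ge i-k$ and $xR^kz'\sim_{i-k}z$ for some $z'$. This follows by induction on $k$.
- (β) A walk $x_0Rx_1R\cdots$ yields a walk $[x_0]_i,[x_1]_{i-1},\dots$, with levels truncated at $0$.

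Let $(a,b)\in\Sigma$ and take an $a$-walk from $[x]_i$ to $[z]_j$.

If $i\le a$, then (α) and (β) give an $i$-walk from $[x]_i$ to level $0$. Since $i<b$, it extends to a $b$-walk ending at $[z]_j$.

If $i>a$, then (α) gives $j\geq i-a$ and $xR^az'\sim_{i-a}z$. Hence $xR^bz'$. Apply (β) to the first $b-1$ steps of such a walk. Since $b>a$, the world reached sees $[z]_j$. ∎

A single pair is never critical, and $a=b$ gives $\mathbf K$. So Propositions 2–4 prove **Theorem A**. We also have (3)⇒(1)⇒(2) in Theorem B.

## 4. Undecidability

### 4.1. Tools for both reductions

**Completion.** Let $H$ be a countable graph and $\Sigma$ a finite set of pairs with positive second coordinates. At each stage, choose $(a,b)\in\Sigma$ and vertices $x,y$ joined by an $a$-walk but by no $b$-walk. *Attach* a path of length $b$ from $x$ to $y$ with fresh interior vertices. With a fair schedule, the union of the stages satisfies all inclusions in $\Sigma$. We call it a *completion* of $H$.

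**Formulas.** For a finite set of colours $s$, take variables $p_s$. An *$s$-world* is a world satisfying $p_s$. We do not require these variables to be mutually exclusive. We use three kinds of constraints.

- *Unfolding a finite, partially coloured graph $G_0$ with root $r$.* Take a variable $o_v$ for each vertex. Require $o_v\to\Diamond o_{v'}$ for each edge $(v,v')$, and $o_v\to p_s$ if $v$ has colour $s$.
- *Every $k$-walk from an $s$-world to a $t$-world has a $u$-world at position $i$.* This is $p_s\to\Box^i(\Diamond^{k-i}p_t\to p_u)$.
- *Prohibitions* $\neg p_s$ and $p_s\to\Box^k\neg p_t$.

For a conjunction $\psi$ of such constraints, put
$$\varphi=o_r\wedge\bigwedge_{i<n}\Box^i\psi.\tag{4}$$
Suppose every $n$-walk in a frame can be shortened, and $\varphi$ holds at $w$. Then $\psi$ holds at every world reachable from $w$. In particular, every walk from the root of $G_0$ has a copy starting at $w$, with the same colours.

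### 4.2. A hyperbolic grid

Suppose $\Sigma$ has a critical pair. Choose one, $(a,b)$, with $b$ least. Then $a\ge2$, since $b-a\notin N(\Sigma)$. Fix a contraction $(n,m)\in\Sigma$ with $m=m(\Sigma)>b$. Put
$$q=b-a+1\ge2,\qquad h=b+1.$$

We reduce from the following problem. The input is a finite alphabet $A$, letters $\#,\mathsf{start},\mathsf{halt}\in A$, and a function $f:A^2\to A$. Define infinite words by
$$v^0=\mathsf{start}\,\#\#\cdots,\qquad v^{g+1}_k=f(v^g_{k-1},v^g_k),\qquad\text{where }v^g_{-1}=\#.$$
Does $\mathsf{halt}$ ever appear?

This problem is undecidable. A Turing machine on a blank tape is a cellular automaton of radius one. One application of $f$ can pair neighbouring cells, with $(\#,\#)$ identified with $\#$. A second can apply the automaton's rule to two overlapping pairs. So two steps simulate one step of the machine, shifted one cell to the right.

**The graph $H$.** It has a root $r$ and vertices $(g,j)$ for $g\ge0$, $j\ge1$. Write $(g,0)=r$ for every $g$. There are *row edges* $(g,j)\to(g,j+1)$ for all $g,j\geq0$. For $g\ge0$ and $i\ge1$ there is also a *link*: a path of length $a-1$, with fresh interior vertices, from $(g+1,qi)$ to $(g,a-1+i)$.

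For $g,i\ge0$, the *cell* $(g,i)$ has source $(g+1,qi)$ and sink $(g,a+i)$. They are joined by two walks.

- The *short side* has length $a$. For $i\ge1$ it is a link followed by a row edge. For $i=0$ it runs from $r$ along row $g$.
- The *long side* has length $b$. It consists of $q$ edges of row $g+1$ followed by a link.

**Letters.** Give each row vertex a letter from $A\cup\{*\}$, where $*$ is padding. Its *memory* is the last letter other than $*$ strictly to its left, or $\#$ if there is none. The root has letter $*$ and memory $\#$.

Row $0$ has $*$ before position $2a$ and spells $v^0$ from that position on. If the link from $(g+1,qi)$ ends at a vertex with letter $\ell\ne *$ and memory $\mu$, then $(g+1,qi)$ gets the letter $f(\mu,\ell)$. All other letters are $*$.

If $a-1+i\ge2a$, then $qi\ge2a$. So, by induction, letters from $A$ occur only at positions at least $2a$, and each such position is the end of a link. Consequently row $g$, with padding erased, spells $v^g$.

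**Colours.** The root has its own colour, and interiors of links are uncoloured. For $j\ge 1$, the colour of $(g,j)$ records its letter, its memory, $g\bmod h$, $j\bmod qh$, and whether $j=a$. All such tuples count as colours.

A pair $(s,t)$ of colours is *matching* in two cases:

- $s$ is the root colour and $t$ records $j=a$;
- for some integers $g,i$, the colour $s$ records $(g+1\bmod h,\ qi\bmod qh)$, and $t$ records a row congruent to $g$ and a position congruent to $a+i$, both modulo $h$.

The source and sink of every cell have matching colours. These two colours determine all colours on the long side. Indeed, positions and memories are computed from the source, the row number and the last letter from the sink, and the other letters are $*$. This computation makes sense for every matching pair $(s,t)$. Call its result $\lambda(s,t)$.

**Lemma 5.** Let $x,y\in H$ have matching colours. Every walk in $H$ from $x$ to $y$ of length at most $b$ is a side of a cell with source $x$ and sink $y$.

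*Proof.* First let $x=r$, so that $y=(g,a)$. A link increases the position by less than its length. Hence every walk from $r$ to position $j$ has length at least $j$, with equality only if it uses no link.

No link ends at a position below $a$. So if our walk ends with a row edge, it is the short side of the cell $(g,0)$. Otherwise it ends with the link from $(g+1,q)$, preceded by at most $q$ edges. It is then the long side.

Now let $x\ne r$, at position $qi$. The number of links in the walk is congruent to $1$ modulo $h$ and is less than $h$, so it equals $1$. The walk thus consists of $qe$ row edges, a link, and $e'$ row edges. It ends at position $a-1+i+e+e'$. Matching gives $e+e'\equiv1\pmod h$, so $e+e'=1$. The two possibilities are the two sides of the cell. ∎

**Lemma 6.** Let $F$ be a completion of $H$ under $\Sigma$. If $x,y\in H$ have matching colours, then every $b$-walk from $x$ to $y$ in $F$ lies in $H$.

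*Proof.* Suppose not. Among the attached paths that the walk uses, let $\pi$ be the one attached last, say for $(a',b')\in\Sigma$. At that stage the interior of $\pi$ meets no other edges, so the walk traverses all of $\pi$. Hence $b'\le b<m$, and $(a',b')$ is an expansion.

Replace one traversal of $\pi$ by the $a'$-walk that caused its attachment. The length drops by $b'-a'$. Repeat until the walk lies in $H$.

By Lemma 5, the result is the short side of a cell. The drops therefore sum to $b-a\notin N(\Sigma)$, so one of the pairs $(a',b')$ involved is critical. By the choice of $b$, it has $b'=b$.

A path of length $b$ can occur in this process only as the whole original walk. So it was attached from $x$ to $y$ at a time when no $b$-walk joined them. But the long side of the cell is such a walk, and it lies in $H$. This is a contradiction. ∎

### 4.3. Proof of Theorem B

The colours along row $0$ are ultimately periodic. Let $G_0$ be a finite path leading into a cycle whose unfolding is this row, starting at $r$. Let $\psi$ express:

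1. the unfolding of $G_0$;
2. for each matching pair $(s,t)$, every $b$-walk from an $s$-world to a $t$-world carries the colours $\lambda(s,t)$ at positions $1,\dots,q$;
3. no colour with the letter $\mathsf{halt}$ occurs.

The formula $\varphi$ in (4) is computable from the input.

Suppose $\mathsf{halt}$ never appears. Take a completion of $H$, leave its new vertices uncoloured, and interpret the variables $o_v$ along row $0$. By Lemmas 5 and 6, $\psi$ holds everywhere. So $\varphi$ is satisfiable in a $\mathbf K_\Sigma$-frame.

Conversely, suppose $\varphi$ holds at a world $w$ of a model on a $\mathbf K_\Sigma$-frame. We show that for every $g$ there is an infinite walk $w=x_0Rx_1R\cdots$ carrying the colours of row $g$. For $g=0$ this is constraint 1.

Given such a walk for row $g$, construct $w=y_0Ry_1R\cdots$ in blocks of $q$ steps, maintaining
$$y_{qi}\,R^{a-1}\,x_{a-1+i}.$$
This holds for $i=0$. If it holds for $i$, then $y_{qi}R^ax_{a+i}$, and so $y_{qi}R^bx_{a+i}$. Take the first $q$ steps of such a $b$-walk as the next block. By constraint 2 they have the colours of row $g+1$. The remaining $a-1$ steps give the invariant for $i+1$.

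Thus every colour of $H$ occurs at a world reachable from $w$. By constraint 3, $\mathsf{halt}$ never appears.

So $\mathbf K_\Sigma$ is undecidable. This proves (2)⇒(3) and completes **Theorem B**. ∎

**Corollary 7.** For $2\le a<b$, the global consequence relation of the decidable logic $\mathbf K\oplus\Diamond^ap\to\Diamond^bp$ is undecidable.

*Proof.* Run the same construction with $\Sigma=\{(a,b)\}$. The proof of Lemma 6 applies, with every attached path having length $b$. Hence $\neg o_r$ follows globally from $\psi$ over the frames of the logic exactly when $\mathsf{halt}$ appears. The logic is canonical, so this is its global consequence relation. ∎

## 5. Proof of Theorem C

Fix $n>m\ge2$ and put $q=n-m+1\ge2$.

### 5.1. Lossy channel systems

A *lossy channel system* has a finite set $Q$ of states, a finite set $M$ of messages, and a set $\Delta$ of transitions. A configuration is a pair in $Q\times M^*$. A transition $(\sigma,!\mu,\sigma')$ appends $\mu$ to the channel, and a transition $(\sigma,?\mu,\sigma')$ removes $\mu$ from its front. Any message may be lost at any time.

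Deciding whether a state $\sigma_f$ is reachable from $(\sigma_0,\varepsilon)$ is $\mathbf F_{\omega^\omega}$-complete, and in particular not primitive recursive [CS, S].

Add all transitions $(\sigma,?\mu,\sigma)$. This does not change the reachable configurations. Every reachable state is now reachable without losses, since a message can be discarded when it arrives at the front.

Use the alphabet $\Delta\sqcup M\sqcup Q\sqcup\{\#,*\}$. A word is *good* if, after erasing $*$, it lies in $\Delta^*M^*\#^*$ or has the form $uw\#^k\sigma$, where $u\in\Delta^*$ and $(\sigma,w)$ is reachable.

Let $\theta$ be the following deterministic letter-to-letter transducer. It copies $*$ without changing state. On words without $*$, it is defined exactly on the prefixes of the left-hand sides below, where $u\in\Delta^*$ and $w\in M^*$:
$$\begin{aligned}
\delta\,u\,w\,\#\,\#^k\sigma&\ \mapsto\ *\,u\,w\,\mu\,\#^k\sigma' &&\text{for }\delta=(\sigma,!\mu,\sigma'),\\
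\delta\,u\,\mu\,w\,\#^k\sigma&\ \mapsto\ *\,u*w\,\#^k\sigma' &&\text{for }\delta=(\sigma,?\mu,\sigma').
\end{aligned}$$
It needs $O(|\Delta|)$ states. Good words are closed under taking subsequences and under $\theta$, where it is defined.

### 5.2. The formula

The formula describes sweeps back and forth between two end markers. Rightward sweeps apply $\theta$, and leftward sweeps copy.

The colours are the markers $\vdash,\dashv$ and the *tokens*. A token $t$ consists of:

- a generation $g(t)\in\mathbb Z_4$, according to which it is *even* or *odd*;
- a letter $\ell(t)$ and a transducer state $z(t)$;
- two indices $i(t),j(t)\in\mathbb Z_{q+1}$;
- a bit saying whether it is *first*.

Informally, $i(t)$ is the token's position in its sweep, and $j(t)$ is the position of the token it has read.

A pair $(s,t)$ is a *rightward rule* if:

- $t$ is an odd token that is not first;
- either $s={\vdash}$, or $s$ is a token with $g(s)=g(t)+1$ and $i(t)=j(s)+1$;
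- $\theta$ has a transition on $\ell(t)$ from $z(s)$, where $z(\vdash)$ means the initial state.

Its *product* is the following token $u$. We have $g(u)=g(t)+1$ and $j(u)=i(t)$. The letter and state of $u$ are the output and target of that transition. If $s={\vdash}$, then $u$ is first and $i(u)=0$. Otherwise $u$ is not first and $i(u)=i(s)+1$. We say that $u$ *reads* $t$.

*Leftward rules* are the mirror image. Interchange $s$ with $t$, $\vdash$ with $\dashv$, and odd with even, and replace $\theta$ by the identity transducer. The generations ensure that no pair is a rule in both directions.

Let $G_0$ be a finite graph with a root coloured $\vdash$ and one vertex coloured $\dashv$, in which every vertex lies on a walk from $\vdash$ to $\dashv$. These walks are to be exactly those of the form
$$\vdash,\quad t_1,\dots,t_k,\quad n-1\text{ uncoloured vertices},\quad\dashv .$$
Here the tokens have generation $0$, their $i$-indices are $0,1,2,\dots$, and only $t_1$ is first. Their letters, with $*$ erased, form a word in $\Delta^*\#^*\sigma_0$. Their other components are fixed arbitrarily. The product of a finite automaton with a counter gives such a graph of polynomial size.

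Let $\psi$ express:

1. the unfolding of $G_0$;
2. for each rule $(s,t)$, no walk from an $s$-world to a $t$-world has length less than $m$, and every such $m$-walk carries the product at position $1$ (rightward) or $m-1$ (leftward);
3. no token with the letter $\sigma_f$ occurs.

Define $\varphi$ by (4). It is computable in polynomial time. The next two lemmas show that, for every $L$ as in Theorem C, $\neg\varphi\in L$ if and only if $\sigma_f$ is reachable.

### 5.3. Reachability implies unsatisfiability

**Lemma 8.** If $\sigma_f$ is reachable, then $\varphi$ has no model with $R^n\subseteq\bigcup_{j\le m}R^j$.

*Proof.* Suppose $\varphi$ holds at $w$ in such a model. An *even row* is a walk
$$wRx_1R\cdots Rx_kR^ne,$$
where $e$ is a $\dashv$-world, together with a chosen token true at each $x_h$. The tokens must have one even generation and $i$-indices $0,1,2,\dots$, and exactly the token at $x_1$ must be first. An *odd row* is the mirror image, $wR^ny_kR\cdots Ry_1Re$, with an odd generation.

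Take an even row with $q\mid k$. The colours at $x_k$ and $e$ form a leftward rule. The frame condition and constraint 2 give $x_kR^{m-1}y_1Re$, where $y_1$ reads $x_k$.

Suppose $y_l$ reads $x_h$, where $q\mid h$, $h>q$ and $x_hR^{m-1}y_l$. Then $x_{h-q}R^ny_l$. The tokens at these two worlds form a leftward rule, because $-q\equiv1\pmod{q+1}$. So we obtain $x_{h-q}R^{m-1}y_{l+1}Ry_l$, where $y_{l+1}$ reads $x_{h-q}$.

The process ends with $wR^qx_qR^{m-1}y_{k/q}$. Since $q+m-1=n$, we have an odd row. From left to right, it carries the letters of $x_q,x_{2q},\dots,x_k$.

If $q^2\mid k$, the mirror argument applied to this odd row gives a new even row. It spells the $\theta$-image of the letters of $x_q,x_{q+q^2},x_{q+2q^2},\dots$, provided that image is defined.

Let $\mathrm{pad}$ replace each letter $\ell$ by $*^{q-1}\ell\,*^{q^2-q}$. We have shown that an even row spelling $\mathrm{pad}(v)$ yields one spelling $\theta(v)$, if this is defined. Moreover, $\theta$ commutes with $\mathrm{pad}$.

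Take a lossless run $\delta_1\cdots\delta_\nu$ reaching $\sigma_f$, and put $v=\delta_1\cdots\delta_\nu\#^\nu\sigma_0$. Constraint 1 gives an even row spelling $\mathrm{pad}^\nu(v)$. Hence there is one spelling $\theta^\nu(v)$. This word contains $\sigma_f$, contradicting constraint 3. ∎

### 5.4. Unreachability implies satisfiability

**Lemma 9.** If $\sigma_f$ is unreachable, then $\varphi$ has a model with $R^{m+1}\subseteq R^m$.

*Proof.* Complete $G_0$ under $\{(m+1,m)\}$. When a path is attached between vertices whose colours form a rule, colour its vertex at position $1$ or $m-1$, as appropriate, by the product. Call it a *rule path*. Call the other attached paths *plain*. All other new vertices stay uncoloured.

Interpret $p_s$ by the colouring, and make $o_v$ true exactly at $v$. Constraint 1 then holds.

**Constraint 2.** Take a walk of length at most $m$ from $x$ to $y$, whose colours form a rule $(s,t)$. We show that it is a rule path attached from $x$ to $y$.

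Suppose it uses a plain path, and take the last attached plain path that it uses. All other edges meeting the interior of that path belong to later plain paths. So the walk traverses the whole path, and hence equals it. This is impossible, since $(s,t)$ is a rule.

The walk therefore lies in the union of $G_0$ and the rule paths. It is too short to traverse a final segment of $G_0$, which has length $n$. Cutting it at coloured vertices gives pieces of two kinds.

- *Row edges* have length $1$. They join consecutive tokens of one generation, or lead from $\vdash$ to a first even token, or from a first odd token to $\dashv$. Along them the index $i$ increases by one between even tokens and decreases by one between odd tokens.
- *Links* have length $m-1$ and lead from an even token to an odd token. One end was created by reading the other. The reader's generation is greater by one, and the token read is not first.

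The walk must pass from the even side to the odd side, and cannot return. So it contains exactly one link, say from $x'$ to $y'$, and at most one row edge.

Suppose the rule is rightward; the other case is symmetric. Then $x'$ is the reader. If $s$ is a token, this follows from the generations. If $s={\vdash}$, it follows because $x'$ is first.

If $x'=x$, then $y$ is $y'$ or a row successor of $y'$. Hence $i(t)\in\{j(s),j(s)-1\}$. This contradicts $i(t)=j(s)+1$, since $q+1\ge3$.

So the walk is a row edge into $x'$ followed by a link whose reader is $x'$. The only such edge and link are those of the rule path that created $x'$. This proves constraint 2.

**Constraint 3.** Extend $\ell$ to sequences of tokens. A *snapshot* is a word ${\vdash}\alpha\beta{\dashv}$, where $\alpha$ consists of tokens of one even generation and $\beta$ of tokens of one odd generation. It must have one of three forms.

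- **(0)** $\beta$ is empty and $\ell(\alpha)$ is good.
- **(→)** $\alpha=\alpha'u$ and $\beta=t\beta'$, with $g(u)=g(t)+1$ and $j(u)=i(t)$. For some word $v$ such that $v\,\ell(\beta)$ is good, $\alpha$ records the outputs and successive states of $\theta$ on $v\,\ell(t)$.
- **(←)** $\alpha=\alpha's$ and $\beta=u\beta'$, with $g(u)=g(s)+1$, $j(u)=i(s)$ and $\ell(u)=\ell(s)$. The word $\ell(\alpha'\beta)$ is good.

In every snapshot, both $\ell(\alpha)$ and $\ell(\beta)$ are good. In particular, no snapshot contains the letter $\sigma_f$.

Choose two positions of a snapshot whose colours, from left to right, form a rule $(s_1,t_1)$. Replace everything strictly between them by the product. We claim that the result is a snapshot.

If $s_1={\vdash}$, the result has form (→) with $v$ empty, because suffixes of $\ell(\beta)$ are good. If $t_1={\dashv}$, it has form (←), because prefixes of $\ell(\alpha)$ are good.

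Otherwise $s_1$ lies in $\alpha$ and $t_1$ in $\beta$. The generations force the rule to have the same direction as the snapshot. The indices show that the two positions are not adjacent.

Consider the snapshot's good word, $v\,\ell(\beta)$ or $\ell(\alpha'\beta)$. The part of $\alpha$ ending at $s_1$ corresponds to a prefix of this word. The part of $\beta$ starting at $t_1$ corresponds to a suffix. They could overlap only if the two positions were adjacent. So their concatenation is a subsequence of a good word, and is good. It witnesses that the result is a snapshot of the same form. This proves the claim.

We now show, by induction on the stages of the completion, that the colours along every walk from $\vdash$ to $\dashv$ form a subsequence of a snapshot. In $G_0$ they form a snapshot of form (0).

When a path $\pi$ is attached, use a second induction on the number of traversals of $\pi$. Replace one traversal by the older walk that caused the attachment. The colours of the resulting walk form a subsequence of a snapshot. If $\pi$ is plain, restoring it only deletes colours. If $\pi$ is a rule path, apply the claim at the positions corresponding to its endpoints.

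Every vertex of the completion lies on a walk from $\vdash$ to $\dashv$. So no vertex carries the letter $\sigma_f$. Hence $\psi$ holds everywhere and $\varphi$ holds at the root. ∎

This completes the proof of **Theorem C**.

## 6. Remaining questions

The exact complexity of $\mathbf K\oplus\Diamond^3p\to\Diamond^2p$ is open, since our proof of decidability gives no explicit upper bound. We have also not settled the FMP for the variants $\Diamond^np\to p\vee\Diamond^mp$ with $n>m\ge2$ considered in [D], although Theorem C applies to them.
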